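\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[left=2.3cm,right=2.3cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Vol}{Vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Weyl law for resonances]{On the Weyl law for resonances of compactly
supported metric perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

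\begin{document}

\begin{abstract}
We study the scattering resonances of $-\Delta_g+q$ in odd dimension $d\ge3$,
where the smooth metric $g$ and the smooth potential $q$ are trivial outside a
ball. The ball may also contain an obstacle. We prove that, for generic
coefficients, the number of resonances of modulus at most $r$ is asymptotic to
an explicit multiple of $r^d$, and we determine their limiting distribution. The
same law holds without any genericity assumption when the coefficients are
radial, of one sign and not too flat in an arbitrarily thin outer layer,
whatever lies inside that layer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Resonances describe the frequencies and decay rates of waves that can escape to
infinity. For an open system they play the role that eigenvalues play for a
closed one. A basic problem of the subject is to find the analogue of Weyl's
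law, that is, the asymptotics of the number $n(r)$ of resonances in a disc of
large radius $r$. We refer to \cite{DZ} for an introduction. This paper treats
the problem for compactly supported perturbations of the Euclidean metric in odd
dimension $d\ge3$.

Upper bounds are well understood. The estimate $n(r)=O(r^d)$ is due to Melrose
\cite{Me84} for obstacles, to Zworski \cite{Z89b} for potentials, and to
Sj\"ostrand--Zworski \cite{SZ} and Vodev \cite{Vo} for general elliptic
perturbations. Stefanov \cite{St06} found a sharp constant in the bound for the
integrated counting function. It involves only a phase space volume and the
radius of a ball containing the perturbation.

Asymptotics are known in few cases. Apart from dimension one \cite{Z87}, they
have been obtained by separation of variables for radial potentials with a jump
at the boundary of their support \cite{Z89a}, and for impenetrable and
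transparent balls \cite{Z89a,St06}. Starting from the radial examples,
Christiansen \cite{C12}, Dinh--Vu \cite{DV} and Dinh--Nguy\^en \cite{DN} treated
generic bounded potentials supported in a ball. The last two papers prove a Weyl
law for this class and identify the limiting distribution. For other generic
results on potentials see \cite{C05,CH} and the recent paper \cite{Cu}.
Sj\"ostrand \cite{Sj} proved a semiclassical Weyl law near the real axis for
randomly perturbed potentials.

Much less is known for smooth metrics. Existence of resonances was studied in
\cite{ST}, and lower bounds of order $r^d$ hold under strong trapping
assumptions \cite{St99}. On manifolds that are hyperbolic near infinity, the
order of growth is maximal for generic metrics \cite{BCHP}. To our knowledge,
the published literature contains no asymptotic formula for $n(r)$ for a smooth
non-flat compactly supported perturbation of the Euclidean metric.

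We prove such a formula for generic metrics, with no assumption on the geodesic
flow. The constant is the one in Stefanov's upper bound. We first treat
operators with a thin radial outer layer. At complex frequencies, the solutions
generated on the outer sphere are concentrated in the layer and exponentially
small behind it. A monotonicity estimate shows that the effect of the layer is
not exponentially small, so it dominates the effect of the interior. We then
pass to generic operators by Christiansen's method of a complex parameter
\cite{C05}, with a summation over scales in the spirit of \cite{DV}. A complex
metric gives no useful estimates near the real axis. We therefore apply the
method only away from the axis, and recover the remaining resonances from the
scattering phase of the real operator.

\subsection{Mathematical setup and statement of the main result}

Let $d\ge3$ be odd and $B=\{x\in\R^d:|x|<a\}$. Let $O\Subset B$ be an open set
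with smooth boundary, possibly empty, such that $X=\R^d\setminus\overline O$ is
connected. Fix either the Dirichlet or the Neumann condition on $\partial O$. We
denote by $\cP$ the class of self-adjoint operators
\[
P=-\Delta_g+q\quad\text{on }X,
\]
where $g$ is a smooth Riemannian metric on $\overline X$,
$q\in C^\infty(\overline X;\R)$, and
\[
g=dx^2,\quad q=0\qquad\text{for }|x|\ge a.
\]
The resolvent $(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues
meromorphically from $\C_+=\{\Im\lambda>0\}$ to $\C$. Its poles $\lambda_j$,
repeated according to multiplicity, are the \emph{resonances} of $P$. We put
$n_P(r)=\#\{j:|\lambda_j|\le r\}$.

To describe the limit, define for $y\ge0$ and $z\in\C_+$
\begin{align}
\psi(y,z)&=y\log\frac{|y+\sqrt{y^2-z^2}|}{|z|}-\Re\sqrt{y^2-z^2},
\label{eq:psi}\\
h(z)&=\frac{4}{(d-2)!}\int_0^\infty y^{d-2}\max\{-\psi(y,z),0\}\,dy,
\label{eq:h}
\end{align}
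where the square root has positive real part. This is the function that occurs
for the ball \cite{Z89a,St06}. Let $h^*(z)=h(\bar z)$ for $\Im z<0$ and
$h^*(z)=0$ otherwise. The function $h^*$ is subharmonic and homogeneous of
degree $d$ (see Section \ref{ss:upper}). Put
\[
\mu_0=\frac1{2\pi}\Delta h^*,\qquad
c_d=\frac d{2\pi}\int_0^\pi h(e^{i\theta})\,d\theta,\qquad
\tau_d=\frac{\omega_d}{(2\pi)^d},\qquad
v_P=\Vol_g(X\cap B)-|B|,
\]
where $\omega_d$ is the volume of the unit ball. Up to normalization, $\mu_0$ is
the Melrose--Zworski distribution of \cite{DN}. By Jensen's formula it gives
mass $c_d$ to the unit disc.

\begin{defn}
An operator $P\in\cP$ \emph{obeys the Weyl law} if, as $r\to\infty$,
\begin{equation}\label{eq:weyl}
n_P(r)=\big(c_da^d+2\tau_dv_P\big)r^d+o(r^d)
\end{equation}
and, for every $\varphi\in C_c(\C)$,
\begin{equation}\label{eq:dist}
r^{-d}\sum_j\varphi(\lambda_j/r)\longrightarrow
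a^d\int_\C\varphi\,d\mu_0+d\,\tau_dv_P\int_\R\varphi(x)|x|^{d-1}\,dx.
\end{equation}
\end{defn}

\begin{defn}
An operator $P\in\cP$ \emph{has a radial collar} if there are $b_0\in(0,a)$ and
$C_0,\alpha>0$ with the following properties. We have
$\overline O\subset\{|x|<b_0\}$, and on the set $\{b_0<|x|<a\}$:
\begin{itemize}
\item $g=e^{2w}dx^2$, and the functions $w$ and $q$ depend only on $|x|$;
\item either $w,q\ge0$ throughout, or $w,q\le0$ throughout;
\item $|w(x)|+|q(x)|\ge\exp\big(-C_0(a-|x|)^{-\alpha}\big)$.
\end{itemize}
\end{defn}

No condition is imposed on $g$, $q$ or $O$ in $\{|x|\le b_0\}$. Our main result
is the following.

\begin{thm}\label{thm:main}
Let $d\ge3$ be odd, and let $P_0=-\Delta_{g_0}+q_0\in\cP$ have a radial collar.
\begin{enumerate}[(a)]
\item The operator $P_0$ obeys the Weyl law.
\item Let $P_1=-\Delta_{g_1}+q_1\in\cP$ be arbitrary, and set
\begin{equation}\label{eq:segment}
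g_t=(1-t)g_0+tg_1,\qquad q_t=(1-t)q_0+tq_1,\qquad P_t=-\Delta_{g_t}+q_t.
\end{equation}
Then $P_t$ obeys the Weyl law for all $t\in[0,1]$ outside a set of logarithmic
capacity zero. In particular, the exceptional set has Hausdorff dimension zero.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item The choice $O=\emptyset$, $q_0=q_1=0$ gives the result for pure metric
perturbations. Part (b) expresses genericity along families, as in
\cite{C12,DV}. Exceptions do occur, since the Euclidean metric has no
resonances.
\item Operators with a radial collar are dense in $\cP$ in the $C^\infty$
topology. Indeed, $g-dx^2$ and $q$ vanish to infinite order on $\partial B$, so
they can be cut off near $\partial B$ with a small $C^\infty$ error. One then
multiplies the metric by $e^{2\varepsilon w}$, where $w$ is smooth, supported in
$\overline B$, and equal to $\exp(-1/(a-|x|))$ just inside $\partial B$.
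\item The measure $\mu_0$ is absolutely continuous off the real axis, and its
restriction to $\R$ is $d\,\tau_d\omega_d|x|^{d-1}dx$, see \cite{DN}. Hence
\eqref{eq:dist} implies
\[
\lim_{\theta\downarrow0}\lim_{r\to\infty}r^{-d}
\#\{j:0<|\lambda_j|\le r,\ |\arg\lambda_j|<\theta\}=\tau_d\Vol_g(X\cap B).
\]
This is the classical Weyl constant of the manifold $(X\cap B,g)$, even when $g$
is non-trapping. Away from the real axis the limit does not depend on the
operator.
\item The spherical shape of $B$ is used in an essential way. We do not obtain
asymptotics for an obstacle of general shape in the Euclidean metric.
\end{enumerate}
\end{rem}

Section \ref{s:det} expresses the scattering determinant through a single layer
operator and reduces the Weyl law to a lower bound at suitable points. Section
\ref{s:collar} proves this bound, and thus part (a), for operators with a radial
collar. Part (b) is proved in Section \ref{s:generic}.

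\section{The scattering determinant}\label{s:det}

After a dilation we may take $a=1$, and we write $\Sp=\partial B$. Frequencies
will lie in $r\cK$, where $\cK\subset\C_+$ is compact and $r$ is large. The
positive constants $c,C$ may depend on $\cK$ and on the operators. They do not
depend on $r$, on $\lambda\in r\cK$, or on the degree of a spherical harmonic.

\subsection{The scattering matrix and the scattering phase}

Let $(Y_m)$ be a real orthonormal basis of $L^2(\Sp)$ consisting of spherical
harmonics. To the degree $\ell$ we attach the order $\nu=\ell+(d-2)/2$, and we
write $\nu_m$ for the order of $Y_m$. The number of harmonics of degree $\ell$
is
\begin{equation}\label{eq:mult}
N_\ell=\frac{2\ell^{d-2}}{(d-2)!}+O\big((1+\ell)^{d-3}\big).
\end{equation}
Let $J_\nu$ be the Bessel function and $H_\nu=H^{(1)}_\nu$ the Hankel function,
which has no zeros in $\C_+$. Let $\lambda\in\overline{\C_+}\setminus\{0\}$,
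with $\lambda^2$ not an eigenvalue. The scattering matrix
$S(\lambda)=(S_{km})$ is determined by the solutions of $(P-\lambda^2)u_m=0$
that satisfy the boundary condition and, for $|x|\ge1$, have the form
\begin{equation}\label{eq:Sdef}
u_m=|x|^{1-d/2}\Big(J_{\nu_m}(\lambda|x|)Y_m
+\frac12\sum_k(S_{km}-\delta_{km})H_{\nu_k}(\lambda|x|)Y_k\Big).
\end{equation}
It is conjugate to the usual scattering matrix by a constant diagonal unitary
operator. The \emph{scattering determinant} is $s(\lambda)=\det S(\lambda)$.

We use three standard facts. Part (a) below is in \cite{SZ,Vo}, part (b) in
\cite{Z97,PZ}, and part (c) in \cite{C98}, which extends \cite{Me88}. We write
$E_d(z)=(1-z)\exp(z+\dots+z^d/d)$.

\begin{thm}\label{thm:known}
Let $P\in\cP$.
\begin{enumerate}[(a)]
\item We have $n_P(r)=O(r^d)$, and all but finitely many resonances have
negative imaginary part.
\item The function $s$ is meromorphic on $\C$, $|s|=1$ on $\R$, and
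$s(\lambda)s(-\lambda)=1$. There is a polynomial $G$ such that
\[
s(\lambda)=e^{G(\lambda)}\prod_{\lambda_j\notin\R}
\frac{E_d(\lambda/\overline{\lambda_j})}{E_d(\lambda/\lambda_j)}.
\]
\item Write $s(x)=s(0)e^{2\pi i\sigma(x)}$ on $\R$, with $\sigma$ continuous and
odd. Then $\sigma(x)=\tau_dv_Px^d+o(|x|^d)$ as $|x|\to\infty$.
\end{enumerate}
\end{thm}

\subsection{Well-posedness and the single layer operator}

Let $\cV=H^1_0(X)$ in the Dirichlet case and $\cV=H^1(X)$ in the Neumann case.
We use the norm
\[
\norm u_r^2=\norm{\nabla u}_{L^2}^2+r^2\norm u_{L^2}^2.
\]
With $\rho=\sqrt{\det g}$ and $A=\rho g^{-1}$, the form of $P-\lambda^2$ is
\[
\cB(u,\phi)=\int_X\big(A\nabla u\cdot\nabla\overline\phi
+(q-\lambda^2)\rho\,u\overline\phi\big)\,dx.
\]
The single layer operator is defined by $V(\lambda)f=u|_\Sp$, where $u\in\cV$
solves
\begin{equation}\label{eq:weak}
\cB(u,\phi)=\int_\Sp f\overline\phi\,dS\qquad\text{for all }\phi\in\cV.
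\end{equation}
A superscript $\circ$ refers to the free Laplacian on $\R^d$. We put
\[
T(\lambda)=\frac4{i\pi}\big(V(\lambda)-V^\circ(\lambda)\big).
\]
For a family \eqref{eq:segment}, the coefficients $A_t,\rho_t,q_t$ extend to
holomorphic $L^\infty$-valued functions of $t$ near $[0,1]$. They define objects
$\cB_t$, $V_t$ and $T_t$.

\begin{lem}\label{lem:coercive}
Let $P_0,P_1\in\cP$, and let $\cK\subset\C_+$ be compact. There is a connected
open neighbourhood $\cU\subset\C$ of $[0,1]$ such that, for large $r$, all
$\lambda\in r\cK$ and all $t\in\cU$,
\begin{equation}\label{eq:coercive}
|\cB_t(u,u)|\ge c\norm u_r^2\quad(u\in\cV),\qquad
\norm{T_t(\lambda)}_{L^2(\Sp)\to L^2(\Sp)}\le C.
\end{equation}
The operator $T_t(\lambda)$ is holomorphic in $t$ and $\lambda$.
\end{lem}

\begin{proof}
For $t\in[0,1]$ the coefficients are real, and
\[
-\Im\big(\overline\lambda\,\cB_t(u,u)\big)
=\Im\lambda\int_X\big(A_t\nabla u\cdot\nabla\overline u
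+(q_t+|\lambda|^2)\rho_t|u|^2\big)\,dx.
\]
Since $\Im\lambda\ge c|\lambda|$, this gives the first bound for large $r$. We
also have $|\cB_t(u,u)-\cB_{t'}(u,u)|\le C|t-t'|\norm u_r^2$, so the bound
persists in a complex neighbourhood that does not depend on $r$. The
Lax--Milgram theorem and the trace inequality
$\norm u_{L^2(\Sp)}\le C\norm u_r$ give the remaining assertions.
\end{proof}

Let $H=H(\lambda)$ be the diagonal operator $HY_m=H_{\nu_m}(\lambda)Y_m$. Its
inverse is of trace class, because $|H_\nu(\lambda)|$ grows faster than
exponentially in $\nu$.

\begin{lem}\label{lem:formula}
For $P\in\cP$, large $r$ and $\lambda\in r\cK$, we have $S=I+H^{-1}TH^{-1}$.
Consequently,
\begin{equation}\label{eq:formula}
s(\lambda)=\det\big(I+H(\lambda)^{-2}T(\lambda)\big).
\end{equation}
\end{lem}

\begin{proof}
Let $u$ and $u^\circ$ solve \eqref{eq:weak} with $f=Y_m$, and put $\nu=\nu_m$.
The Wronskian $J_\nu H_\nu'-J_\nu'H_\nu=2i/(\pi\lambda)$ gives
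\begin{equation}\label{eq:free}
u^\circ=\frac{i\pi}2|x|^{1-d/2}J_\nu\big(\lambda\min\{|x|,1\}\big)
H_\nu\big(\lambda\max\{|x|,1\}\big)Y_m.
\end{equation}
Let $p=|x|^{1-d/2}J_\nu(\lambda|x|)Y_m$ and $\kappa=\frac{i\pi}2H_\nu(\lambda)$.
The function $\kappa p-u^\circ$ vanishes in $B$, and $P=-\Delta$ on its support.
Hence $(P-\lambda^2)(\kappa p-u^\circ)=-Y_m\delta_\Sp$. It follows that
$p+\kappa^{-1}(u-u^\circ)$ solves the homogeneous equation and satisfies the
boundary condition. As $u-u^\circ$ is square integrable, this solution is $u_m$.
Comparing its trace on $\Sp$ with \eqref{eq:Sdef}, we obtain
\[
\tfrac12H(S-I)Y_m=\kappa^{-1}(V-V^\circ)Y_m.
\]
This is the first assertion. The identity $\det(I+AB)=\det(I+BA)$ gives the
second.
\end{proof}

For complex $t\in\cU$ we define $s_t(\lambda)$ by \eqref{eq:formula}. It is
holomorphic in $t$.

\subsection{An upper bound}\label{ss:upper}

The function $\psi$ in \eqref{eq:psi} is homogeneous of degree one and harmonic
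in $z$. Differentiation gives
\begin{equation}\label{eq:grad}
|\nabla_z\psi|=\frac{|y^2-z^2|^{1/2}}{|z|},\qquad
\partial_y\psi=\log\frac{|y+\sqrt{y^2-z^2}|}{|z|}\ge0.
\end{equation}
Moreover, $\psi(0,z)=-\Im z$, and $\psi(y,z)\ge y$ for $y\ge e^3|z|$. Thus $h$
is continuous, subharmonic and homogeneous of degree $d$, and
$0\le h(z)\le C|z|^{d-1}\Im z$. In particular, $h^*$ is subharmonic on $\C$.

Define
\[
\Phi(\lambda)=\sum_{\ell\ge0}N_\ell\log^+\big(|H_\nu(\lambda)|^{-2}\big).
\]

\begin{lem}\label{lem:upper}
Let $\cK$ and $\cU$ be as in Lemma \ref{lem:coercive}. The following statements
hold for large $r$ and $\lambda\in r\cK$.
\begin{enumerate}[(a)]
\item We have $\log|H_\nu(\lambda)|=\psi(\nu,\lambda)-\frac12\log(\nu+r)+O(1)$.
In particular, there is an $L$ such that $|H_\nu(\lambda)|^2\ge e^\nu$ for
$\nu>Lr$.
\item As $r\to\infty$, $r^{-d}\Phi(rz)\to h(z)$ uniformly for $z\in\cK$.
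\item For all $t\in\cU$, $\log|s_t(\lambda)|\le\Phi(\lambda)+Cr^{d-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $|H_\nu(\lambda)|=\frac2\pi|K_\nu(-i\lambda)|$. By
\cite[\S10.41]{NIST},
\[
K_\nu(\nu\zeta)=\sqrt{\frac\pi{2\nu}}\,
\frac{e^{-\nu\eta}}{(1+\zeta^2)^{1/4}}\big(1+O(\nu^{-1})\big),\qquad
\eta=\sqrt{1+\zeta^2}+\log\frac{\zeta}{1+\sqrt{1+\zeta^2}},
\]
uniformly in each sector $|\arg\zeta|\le\pi/2-\varepsilon$. Take
$\zeta=-i\lambda/\nu$. Then $-\nu\Re\eta=\psi(\nu,\lambda)$, and
$|\nu^2-\lambda^2|$ is comparable to $(\nu+r)^2$. This proves the estimate for
$\nu\ge\nu_0$. For the finitely many remaining orders,
$\psi(\nu,\lambda)=-\Im\lambda+O(1)$, and the estimate follows from the large
argument asymptotics of $H_\nu$.

(b) Only the terms with $\nu\le Lr$ contribute. For these,
\[
\log^+\big(|H_\nu(rz)|^{-2}\big)=2r\max\{-\psi(\nu/r,z),0\}+O(\log r).
\]
By \eqref{eq:mult}, $r^{-d}\Phi(rz)$ is therefore a Riemann sum for
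\eqref{eq:h}, up to a uniform error $o(1)$.

(c) By \eqref{eq:coercive}, each singular value of $H^{-2}T_t$ is at most $C$
times the corresponding singular value of $H^{-2}$. Weyl's inequality yields
\[
\log|s_t(\lambda)|\le\sum_\ell N_\ell\log\big(1+C|H_\nu(\lambda)|^{-2}\big).
\]
For $\nu\le Lr$ we use $\log(1+Cx)\le\log^+x+\log(1+C)$. By (a), the remaining
terms have a bounded sum.
\end{proof}

For a self-adjoint operator, this is essentially the bound behind
\cite{St06}. We shall need it for complex $t$ as well.

\subsection{From the determinant to the resonances}

The next lemma is a potential-theoretic argument of the kind used in
\cite{DN}. Here the scattering phase contributes at leading order.

\begin{lem}\label{lem:criterion}
Let $P\in\cP$. Suppose that for every $z$ in a dense subset of $\C_+$ there are
points $z_k\to z$ with
\begin{equation}\label{eq:criterion}
2^{-kd}\log|s(2^kz_k)|\longrightarrow h(z)\qquad(k\to\infty).
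\end{equation}
Then $P$ obeys the Weyl law.
\end{lem}

\begin{proof}
Put $U_r(z)=r^{-d}\log|s(rz)|$.

\emph{Step 1: convergence in the open half-plane.} On each compact subset of
$\C_+$, the functions $U_{2^k}$ are eventually subharmonic, and Lemma
\ref{lem:upper} gives $U_{2^k}\le h+o(1)$. By \eqref{eq:criterion}, no
subsequence tends to $-\infty$ locally uniformly. Hence every subsequence has a
further subsequence that converges in $L^1_{\rm loc}(\C_+)$ to a subharmonic
function $U\le h$, see \cite[Theorem 4.1.9]{Ho}.

The sub-mean inequality at $z_k$ shows that the mean of $U$ over any small disc
centred at $z$ is at least $h(z)$. Thus $U\ge h$ on a dense set, and by upper
semicontinuity everywhere. We conclude that $U_{2^k}\to h$. If $r=2^k\vartheta$
with $1\le\vartheta<2$, then $U_r(z)=\vartheta^{-d}U_{2^k}(\vartheta z)$. Since
$h$ is homogeneous, $U_r\to h$ in $L^1_{\rm loc}(\C_+)$ as $r\to\infty$.

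\emph{Step 2: convergence up to the real axis.} Fix a disc $D_R=\{|z|<R\}$, and
use the factorization in Theorem \ref{thm:known}. Since $n_P(r)=O(r^d)$, the
factors with $|\lambda_j|>2Rr$ contribute to $U_r$ on $D_R$ at most
\[
Cr^{-d}\sum_{|\lambda_j|>2Rr}(Rr/|\lambda_j|)^{d+1}=O(1)
\]
in absolute value. The other factors, together with $e^G$, contribute
\[
r^{-d}\sum_{|\lambda_j|\le2Rr}
\big(\log|z-\overline{\lambda_j}/r|-\log|z-\lambda_j/r|\big)+\Re p_r(z),
\]
where the polynomials $p_r$ have bounded degree. The normalized sum is bounded
in $L^2(D_R)$. By Step 1, $\Re p_r$ is then bounded in $L^1$ on a small disc in
$D_R\cap\C_+$. It lies in a fixed finite-dimensional space of polynomials, so it
is bounded on $D_R$. Therefore $U_r$ is bounded in $L^2(D_R)$, and $U_r\to h$ in
$L^1(D_R\cap\C_+)$.

\emph{Step 3: counting zeros.} With finitely many exceptions, the zeros of $s$
in $\C_+$ are the points $\overline{\lambda_j}$, and $s$ has finitely many poles
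there. On the real axis $\log|s|=0$, and the Cauchy--Riemann equations give
$\partial_{\Im\lambda}\log|s|=-2\pi\sigma'$. For $\varphi\in C_c^\infty(\C)$,
Green's formula and an integration by parts on $\R$ now give
\[
r^{-d}\sum_j\varphi(\overline{\lambda_j}/r)
=\frac1{2\pi}\int_{\C_+}U_r\,\Delta\varphi
-\int_\R r^{-d}\sigma(rx)\,\partial_x\varphi(x)\,dx+O(r^{-d}).
\]
By Step 2 and Theorem \ref{thm:known}(c), the right-hand side tends to
\[
\frac1{2\pi}\int_{\C_+}h\,\Delta\varphi
+d\,\tau_dv_P\int_\R\varphi(x)|x|^{d-1}\,dx.
\]
After complex conjugation this is \eqref{eq:dist} for smooth test functions. It
extends to $C_c(\C)$ because the counting measures are positive. The limit
measure is homogeneous of degree $d$, so it gives no mass to the unit circle.
Evaluating it on the unit disc yields \eqref{eq:weyl}.
\end{proof}

\section{Operators with a radial collar}\label{s:collar}

We now prove Theorem \ref{thm:main}(a). We do so in a quantitative form, which
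is needed again in Section \ref{s:generic}.

\begin{thm}\label{thm:collar}
Let $P\in\cP$ have a radial collar with exponent $\alpha$. Put
$\gamma=\alpha/(1+\alpha)$, and fix $\beta\in(\gamma,1)$ and $z\in\C_+$. For
every large $r$ there is a point $\lambda_r$ with $|\lambda_r-rz|\le r^\beta$
and
\begin{equation}\label{eq:lower}
\log|s(\lambda_r)|\ge\Phi(\lambda_r)-Cr^{d-1+\beta}\log r.
\end{equation}
In particular, $P$ obeys the Weyl law.
\end{thm}

We compare $P$ with a radial operator that has the same outer layer. Fix
$b\in(b_0,1)$ and a smooth radial function $0\le\chi\le1$ that is supported in
$\{|x|>b_0\}$ and equals one for $|x|\ge b$. Let $P^\flat$ be the operator on
$\R^d$, without an obstacle, with metric $e^{2\chi w}dx^2$ and potential
$\chi q$. Then $P^\flat=P$ for $|x|\ge b$. By rotation invariance,
$T^\flat(\lambda)$ acts on the harmonics of degree $\ell$ as a scalar
$T_\ell(\lambda)$.

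For the rest of the section, $\cK\subset\C_+$ is a closed disc containing $i$
and $z$ in its interior, and $L$ is the constant of Lemma \ref{lem:upper}(a). By
Lemma \ref{lem:coercive}, the functions $T_\ell$ are holomorphic and uniformly
bounded on $r\cK$.

We first show that the interior has an exponentially small effect.

\begin{lem}\label{lem:shield}
For large $r$ and $\lambda\in r\cK$, we have
$\norm{T(\lambda)-T^\flat(\lambda)}\le Ce^{-cr}$.
\end{lem}

\begin{proof}
Let $\norm f_{L^2(\Sp)}=1$, and let $u$ and $u^\flat$ solve \eqref{eq:weak} for
$P$ and $P^\flat$. We use an exponential weight, as in \cite{CT}. Put
$\omega(x)=\max\{1-|x|,0\}$ and $v=e^{\varepsilon r\omega}u^\flat$. Testing the
equation with $e^{\varepsilon r\omega}v$ gives
\[
\int_\Sp f\overline v\,dS
=\cB^\flat(e^{-\varepsilon r\omega}v,e^{\varepsilon r\omega}v)
=\cB^\flat(v,v)+O(\varepsilon)\norm v_r^2.
\]
For a small fixed $\varepsilon>0$, \eqref{eq:coercive} implies
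$\norm v_r\le C$. Fix $b'\in(b,1)$. Then
\begin{equation}\label{eq:decay}
\norm{u^\flat}_{H^1(\{|x|<b'\})}\le Ce^{-cr}.
\end{equation}
Let $\eta$ be a smooth real function that vanishes near $\{|x|\le b\}$ and
equals one for $|x|\ge b'$. Then $\eta u^\flat\in\cV$, and for $\phi\in\cV$,
\[
\cB(\eta u^\flat,\phi)=\cB^\flat(u^\flat,\eta\phi)
+\int A\nabla\eta\cdot
\big(u^\flat\nabla\overline\phi-\overline\phi\nabla u^\flat\big)\,dx.
\]
The first term on the right equals $\cB(u,\phi)$. By \eqref{eq:decay}, the
second is $O(e^{-cr})\norm\phi_r$. Coercivity gives
$\norm{u-\eta u^\flat}_r\le Ce^{-cr}$, and it remains to take traces on $\Sp$.
\end{proof}

The effect of the collar is much larger. At an imaginary frequency this follows
from a monotonicity estimate of the type used for the inverse conductivity
problem in \cite{Ik,KSS}.

\begin{lem}\label{lem:mono}
For large $r$ and $\nu\le Lr$, we have $|T_\ell(ir)|\ge\exp(-Cr^\gamma)$.
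\end{lem}

\begin{proof}
At $\lambda=ir$, the forms $\cB^\circ$ and $\cB^\flat$ are inner products on
$H^1(\R^d)$. Their norms are uniformly equivalent to $\norm\cdot_r$. Write
\[
\cB^\flat(u,\phi)=\cB^\circ\big((I+Q)u,\phi\big).
\]
The operator $Q$ is self-adjoint for $\cB^\circ$, and $c\le I+Q\le C$. Its
quadratic form is
\[
\cB^\circ(Qu,u)=\int\Big((e^{(d-2)\chi w}-1)|\nabla u|^2
+\big(r^2(e^{d\chi w}-1)+\chi q\,e^{d\chi w}\big)|u|^2\Big)dx.
\]
By the sign condition on the collar, all terms have the same sign. Hence
$Q\ge0$ or $Q\le0$.

Let $Y$ be a real normalized harmonic of degree $\ell$, and let $u^\circ$ and
$u^\flat$ solve \eqref{eq:weak} with $f=Y$. Then $u^\flat=(I+Q)^{-1}u^\circ$,
and so
\[
\int_\Sp(u^\flat-u^\circ)Y\,dS=\cB^\circ(u^\flat-u^\circ,u^\circ)
=-\cB^\circ\big(Q(I+Q)^{-1}u^\circ,u^\circ\big).
\]
The spectral theorem now gives
\begin{equation}\label{eq:mono}
|T_\ell(ir)|\ge c\,|\cB^\circ(Qu^\circ,u^\circ)|
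\ge c\int_{b<|x|<1}(|w|+|q|)\,|u^\circ|^2\,dx.
\end{equation}

By \eqref{eq:free}, $u^\circ=K_\nu(r)I_\nu(r|x|)|x|^{1-d/2}Y$ in $B$. For
$\nu\ge\frac12$ and $\xi>0$ we have $I_{\nu+1}(\xi)\le I_\nu(\xi)$ and
$K_{\nu-1}(\xi)\le K_\nu(\xi)$. The recurrence relations therefore give
\[
0<\frac{I_\nu'(\xi)}{I_\nu(\xi)}\le1+\frac\nu\xi,\qquad
0<-\frac{K_\nu'(\xi)}{K_\nu(\xi)}\le1+\frac\nu\xi.
\]
Together with the Wronskian $\xi(I_\nu'K_\nu-I_\nu K_\nu')=1$, they imply
$I_\nu(r)K_\nu(r)\ge(2r+2\nu)^{-1}$. Integrating the first of them, we get
\[
K_\nu(r)I_\nu(r|x|)\ge cr^{-1}e^{-Cr(1-|x|)}\qquad(\tfrac12\le|x|\le1).
\]
Restrict the integral in \eqref{eq:mono} to $\delta<1-|x|<2\delta$. This gives
\[
|T_\ell(ir)|\ge c\,\delta r^{-2}\exp(-C\delta^{-\alpha}-Cr\delta).
\]
The choice $\delta=r^{-1/(1+\alpha)}$ proves the lemma.
\end{proof}

Next we find a single frequency at which no radial mode suffers a strong
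cancellation. Put
\[
F_\ell(\lambda)=H_\nu(\lambda)^2+T_\ell(\lambda),\qquad R=r^\beta.
\]
We use Cartan's estimate in the following form
\cite[Chapter I, Theorem 11]{Le}. Let $F$ be holomorphic on
$|\zeta|\le2e\varrho$, with $|F|\le M$ and $F(0)\ne0$, and let $0<\eta<1$. Then
\begin{equation}\label{eq:cartan}
\log\frac{|F(\zeta)|}{|F(0)|}\ge
-\Big(2+\log\frac{3e}{2\eta}\Big)\log\frac M{|F(0)|}
\end{equation}
for $|\zeta|\le\varrho$, outside a family of discs whose radii have sum at most
$4\eta\varrho$.

\begin{lem}\label{lem:point}
For large $r$ there is a point $\lambda_r$ with $|\lambda_r-rz|\le R$ such that
\begin{equation}\label{eq:point}
|F_\ell(\lambda_r)|\ge e^{-CR\log r}\max\{1,|H_\nu(\lambda_r)|^2\}
\qquad\text{for all }\nu\le Lr.
\end{equation}
\end{lem}

\begin{proof}
Let $D$ and $D^*$ be the closed discs with centre $rz$ and radii $R$ and $12R$.
For large $r$ they lie in $r\cK$. Fix $\nu\le Lr$. By \eqref{eq:grad}, the
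length of $\nabla_\lambda\psi(\nu,\lambda)$ lies between two positive constants
on $r\cK$. By homogeneity, the second derivatives are $O(1/r)$ there. Lemma
\ref{lem:upper}(a) thus gives, uniformly in $\nu$,
\begin{equation}\label{eq:linear}
\log|H_\nu(\lambda)|^2=\log|H_\nu(rz)|^2+\Re\big(\kappa_\nu(\lambda-rz)\big)+o(R)
\qquad(\lambda\in D^*),
\end{equation}
where $\kappa_\nu\in\C$ and $c\le|\kappa_\nu|\le C$. Put
$M_\ell=\max\{1,|H_\nu(rz)|^2\}$. Then $|F_\ell|\le M_\ell e^{CR}$ on $D^*$.

We claim that there is a point $\zeta_\ell\in D$ with
\begin{equation}\label{eq:claim}
|F_\ell(\zeta_\ell)|\ge M_\ell e^{-R}.
\end{equation}
Write $e_\nu=\overline{\kappa_\nu}/|\kappa_\nu|$. If $|H_\nu(rz)|\ge1$, take
$\zeta_\ell=rz+Re_\nu$. Then $|H_\nu(\zeta_\ell)|^2\ge M_\ell e^{cR}$ by
\eqref{eq:linear}, while $|T_\ell|\le C$. This gives \eqref{eq:claim}.

If $|H_\nu(rz)|<1$, then $M_\ell=1$. Let $D'\subset D$ be the closed disc with
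centre $rz-\frac12Re_\nu$ and radius $R/4$. By \eqref{eq:linear},
$|H_\nu|^2\le e^{-cR}$ on $D'$. Map $r\cK$ onto the closed unit disc by a
M\"obius transformation that sends the centre of $D'$ to the origin. The image
of $D'$ contains the disc of radius $1/r$ about the origin, and the image of
$ir$ has modulus at most $1-c$. Hadamard's three circles theorem and the bound
$|T_\ell|\le C$ give
\[
\frac{|T_\ell(ir)|}C\le\Big(\max_{D'}\frac{|T_\ell|}C\Big)^{c/\log r}.
\]
By Lemma \ref{lem:mono},
$\max_{D'}|T_\ell|\ge\exp(-Cr^\gamma\log r)=e^{-o(R)}$. At a point where this
maximum is attained, $T_\ell$ dominates $H_\nu^2$. So \eqref{eq:claim} holds in
this case too.

Apply \eqref{eq:cartan} with centre $\zeta_\ell$, $\varrho=2R$ and $\eta=1/r$.
This is allowed because $4eR+R<12R$. We obtain
$|F_\ell|\ge M_\ell e^{-CR\log r}$ on $D$, outside a set of area at most
$\pi(8R/r)^2$. There are only $O(r)$ degrees with $\nu\le Lr$, so for large $r$
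these sets do not cover $D$. Choose $\lambda_r\in D$ outside all of them.
Finally, \eqref{eq:linear} gives
$M_\ell\ge e^{-CR}\max\{1,|H_\nu(\lambda_r)|^2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collar}]
We evaluate everything at the point $\lambda_r$ of Lemma \ref{lem:point}. Let
$F=H^2+T^\flat$ be the diagonal operator with entries $F_\ell$. For $\nu>Lr$,
Lemma \ref{lem:upper}(a) gives
\begin{equation}\label{eq:tail}
|F_\ell H_\nu^{-2}-1|\le Ce^{-\nu},\qquad|F_\ell|^{-1}\le2e^{-\nu}.
\end{equation}
Thus $F$ is invertible, and
\[
I+H^{-2}T=(I+H^{-2}T^\flat)\big(I+F^{-1}(T-T^\flat)\big).
\]
There are $O(r^{d-1})$ harmonics with $\nu\le Lr$. By \eqref{eq:point} and
\eqref{eq:tail}, the first factor satisfies
\[
\log|\det(I+H^{-2}T^\flat)|=\sum_\ell N_\ell\log|F_\ell H_\nu^{-2}|
\ge\Phi(\lambda_r)-Cr^{d-1}R\log r.
\]
The same estimates and Lemma \ref{lem:shield} bound the trace norm in the second
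factor:
\[
\norm{F^{-1}(T-T^\flat)}_{\rm tr}
\le Ce^{-cr}\big(r^{d-1}e^{CR\log r}+1\big).
\]
This tends to zero because $R\log r=o(r)$. The determinant of the second factor
therefore tends to one, and \eqref{eq:lower} follows from \eqref{eq:formula}.

Now take $r=2^k$ and $z_k=\lambda_r/r$. By \eqref{eq:lower} and Lemma
\ref{lem:upper}(b),(c), condition \eqref{eq:criterion} holds. Since $z\in\C_+$
was arbitrary, Lemma \ref{lem:criterion} shows that $P$ obeys the Weyl law.
\end{proof}

\section{The Weyl law for generic operators}\label{s:generic}

It remains to remove the symmetry of the outer layer. The upper bound of Lemma
\ref{lem:upper} does not depend on $t$, and Theorem \ref{thm:collar} says that
it is almost attained at $t=0$. Superharmonicity transfers this property to
almost all other parameters.

\begin{thm}\label{thm:generic}
Let $P_0\in\cP$ have a radial collar, let $P_1\in\cP$, and define $P_t$ by
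\eqref{eq:segment}. There is a polar set $\mathcal E\subset\C$ such that $P_t$
obeys the Weyl law for every $t\in[0,1]\setminus\mathcal E$.
\end{thm}

\begin{proof}
Fix $z\in\C_+$ and a closed disc $\cK\subset\C_+$ centred at $z$. Let $\cU$ be
given by Lemma \ref{lem:coercive}, and let $C_1$ be the constant in Lemma
\ref{lem:upper}(c). Apply Theorem \ref{thm:collar} to $P_0$ with $r=2^k$, and
write the resulting points as $2^kz_k$. Then $z_k\to z$. For $k\ge k_0$, with
$k_0$ large, put
\[
\delta_k(t)=2^{-kd}\Big(\Phi(2^kz_k)+C_12^{k(d-1)}-\log|s_t(2^kz_k)|\Big),
\qquad t\in\cU.
\]
These functions are non-negative by Lemma \ref{lem:upper}(c). They are
superharmonic because $s_t$ is holomorphic in $t$. By \eqref{eq:lower},
\[
\delta_k(0)\le Ck\,2^{-k(1-\beta)}.
\]
The series $\sum_{k\ge k_0}\delta_k$ is therefore finite at $t=0$. It is an
increasing limit of superharmonic functions on the connected set $\cU$, so it is
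superharmonic. Consequently it is finite outside a polar set $\mathcal E_z$, see
\cite[Theorem 3.5.1]{Ra}.

For $t\in[0,1]\setminus\mathcal E_z$ we have $\delta_k(t)\to0$. By Lemma
\ref{lem:formula}, $s_t$ is the scattering determinant of $P_t$. Lemma
\ref{lem:upper}(b) then shows that \eqref{eq:criterion} holds for $P_t$ at the
point $z$.

Let $\mathcal E$ be the union of the sets $\mathcal E_z$ over a countable dense
set of points $z\in\C_+$. This set is polar. For
$t\in[0,1]\setminus\mathcal E$, Lemma \ref{lem:criterion} applies to $P_t$ and
gives the Weyl law.
\end{proof}

Polar sets have logarithmic capacity zero, so this completes the proof of
Theorem \ref{thm:main}.

\begin{rem}
The neighbourhood $\cU$ shrinks as $z$ approaches the real axis, and no
uniformity in $z$ is needed. The passage to the axis takes place in Lemma
\ref{lem:criterion}, after a real value of $t$ has been fixed. This is why the
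argument applies to the principal part of the operator, even though the constant
in \eqref{eq:weyl} then varies with $t$.
\end{rem}

\end{document}
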